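\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{theoremX}{Theorem}
\renewcommand{\thetheoremX}{\Alph{theoremX}}
\newtheorem{corollaryX}[theoremX]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\Qbar{\overline{\Q}}
\def\Fbar{\overline{\F}_p}
\def\Griff{\mathrm{Griff}}
\def\CH{\mathrm{CH}}
\def\Hom{\mathrm{Hom}}
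\def\End{\mathrm{End}}
\def\Der{\mathrm{Der}}
\def\Spec{\mathrm{Spec}\,}
\def\uPerf{\underline{\mathrm{Perf}}}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\begin{document}

\title{Rigidification of curves on Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth curve on a complex Calabi-Yau threefold can be made infinitesimally rigid, by attaching covers of complete intersection curves, if and only if it is defined over the algebraic closure of the field of moduli of the threefold.
It follows that every connected component of the moduli stack of perfect complexes survives every deformation of the threefold.
We also prove that all algebraic cycles on a Calabi-Yau threefold over $\overline{\mathbb{F}}_p$ lift along every lifting of the threefold.
As an application, the Griffiths group of every complex Calabi-Yau threefold has infinite rank.
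\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Moduli stacks of perfect complexes on Calabi-Yau $n$-folds are $(2-n)$-shifted symplectic \cite{PTVV}.
Park and You \cite[Thm.~4.1]{PY} determined when the $B\mathbb{G}_m$-action on these stacks is Hamiltonian in families.
For $n=2$ this happens exactly when the classical relative Picard stack is flat, so that no line bundle is lost under deformation.
For $n\geq 3$ it happens in every family.
This suggests a geometric question: can an algebraic cycle on a Calabi-Yau threefold be lost under deformation?

Individual curves can be lost.
The Fermat quintic contains one-parameter families of lines, and only finitely many of these lines persist in a general one-parameter deformation \cite{AK}.
On a Calabi-Yau threefold the obstruction space of a curve is dual to its space of first-order deformations, so the curves that are certain to survive are those that cannot move.

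We show that there are enough such curves to account for all algebraic cycles.
We then use this to solve a problem on algebraic cycles in which no deformation appears: every Calabi-Yau threefold has a Griffiths group of infinite rank.

\subsection*{Rigidification}

By a \emph{Calabi-Yau threefold} we mean a smooth connected projective threefold $X$ over an algebraically closed field such that
\[K_X\simeq \O_X,\qquad H^1(X,\O_X)=0,\qquad H^0(X,T_X)=0.\]
In characteristic zero the last condition follows from the others.
A \emph{rigid curve} on $X$ is an unramified map $f\colon \Gamma\to X$ from a projective nodal curve whose normal bundle satisfies $H^0(\Gamma,N_f)=0$.

For a complex Calabi-Yau threefold $X$, let $k_X\subseteq \C$ be an algebraically closed field of definition of least transcendence degree.
This is the algebraic closure of the field of moduli.
For example, $k_X=\Qbar$ if $X$ is defined over a number field.

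\begin{theoremX}[Corollary \ref{Cor:Belyi}]\label{Thm:A}
Let $C$ be a smooth connected curve in a complex Calabi-Yau threefold $X$.
Then $C$ is a component of a rigid curve on $X$ if and only if $C$ is defined over $k_X$.
In this case the other components can be taken to be \'etale covers of complete intersection curves.
\end{theoremX}

Nothing is assumed about the Hilbert scheme at $C$, which may be non-reduced or of positive dimension.

The proof has three steps.
\begin{enumerate}
\item Incidences among complete intersection curves can encode addition and multiplication.
We construct configurations in which every first-order deformation preserving the incidences comes from a projective vector field and a derivation of the ground field (Lemma \ref{Lem:Arithmetic}).
\item Further incidences force the Kodaira-Spencer class of this derivation to vanish.
Over $k_X$, such a configuration therefore cannot move, and it can be made to pass through prescribed points (Theorem \ref{Thm:Config}).
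\item We glue $C$ and the configuration along a minimal set of incidences.
By the self-duality of the normal bundle, the resulting nodes cannot be smoothed (Proposition \ref{Prop:Gluing}).
\end{enumerate}

\subsection*{Lifting}

Rigid curves extend along every deformation of $X$, and so do complete intersections.
Our construction also works over truncated Witt rings, and gives the following.

\begin{theoremX}[Corollary \ref{Cor:Chow}]\label{Thm:B}
Let $\cX$ be a smooth projective scheme over a henselian discrete valuation ring $O$ with fraction field $K$ and residue field $\Qbar$ or $\Fbar$.
Assume that the closed fiber $X$ is a Calabi-Yau threefold.
Then the specialization map of integral Chow rings
\[\CH^*(\cX_K)\longrightarrow \CH^*(X)\]
is surjective.
If $O=W(\Fbar)$, then $K_0(\cX)\to K_0(\cX\otimes O/p^n)$ is surjective for every $n\geq1$.
\end{theoremX}

For instance, every line over $\Qbar$ on the Fermat quintic is rationally equivalent to the specialization of a cycle on the generic quintic.
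Modulo algebraic equivalence, no hypothesis on the field is needed.

\begin{corollaryX}[Corollary \ref{Cor:Perf}]\label{Cor:C}
Let $\cX\to B$ be a smooth projective family of complex Calabi-Yau threefolds over a scheme of finite type, and let $b\in B(\C)$.
Every connected component of the moduli stack $\uPerf(\cX_b)$ contains a perfect complex that extends over an \'etale neighborhood of $b$.
\end{corollaryX}

This answers the question above.
Both statements fail for threefolds of general type, by Koll\'ar's examples \cite{Kol}.
For Calabi-Yau fourfolds, the analogue of Corollary \ref{Cor:C} along Hodge loci would contain the variational Hodge conjecture, and our method does not reach that case.

\subsection*{Griffiths groups}

Let $\Griff(X)$ be the group of homologically trivial $1$-cycles on $X$ modulo algebraic equivalence.

\begin{theoremX}[Theorem \ref{Thm:Griff}]\label{Thm:D}
For every complex Calabi-Yau threefold $X$, the vector space $\Griff(X)\otimes\Q$ is infinite-dimensional.
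\end{theoremX}

This includes every smooth quintic, every rigid Calabi-Yau threefold, and every Calabi-Yau threefold over $\Qbar$.
To prove it, we use Theorem \ref{Thm:B} to approximate formal $p$-adic cycles by algebraic ones.
We then detect these cycles by an invariant with values in $H^3(X,\O_X)$, obtained from Beilinson's computation of relative $K$-theory \cite{Bei}.

\subsection*{Related work}

Clemens \cite{Cle} proved Theorem \ref{Thm:D} for a very general quintic, and Voisin \cite{Voi1} for a very general deformation of a non-rigid Calabi-Yau threefold.
Their arguments vary the threefold.
Over $\Qbar$, infinite rank was known for special threefolds, beginning with Schoen's work on complex multiplication cycles \cite{Sch}.
In characteristic zero, the homological form of Corollary \ref{Cor:C} follows from Voisin's theorem on integral Hodge classes \cite{Voi2}.
Koll\'ar and Tian \cite{KT} studied the specialization of $1$-cycles modulo algebraic equivalence on separably rationally connected varieties.
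Bloch, Esnault and Kerz \cite{BEK} determined when a rational $K$-theory class lifts formally to characteristic zero.
Theorem \ref{Thm:B} produces algebraic lifts.

Several ingredients of our proof are classical.
Attaching curves to remove obstructions is the method of combs, as in \cite{GHS}.
Encoding arithmetic by incidences goes back to von Staudt, and was used by Mn\"ev and by Vakil \cite{Vak}.
The characterization of arithmetic objects by rigid configurations originates in Belyi's theorem \cite{Bel}, and Paranjape \cite{Par} used rigid line arrangements for this purpose.
The count of torsion points in Lemma \ref{Lem:Cover} follows an idea of Raynaud \cite{Ray}.

The rigidification of \cite{PY} removes automorphisms, whereas ours removes deformations.
That paper motivated our question, but our proofs do not depend on it.

\subsection*{Notation and conventions}

\begin{itemize}
\item All local rings are noetherian with algebraically closed residue field.
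\item A \emph{Calabi-Yau threefold over a local ring} is a smooth projective scheme whose closed fiber is a Calabi-Yau threefold.
\item In \S\S\ref{Sec:Rigid}--\ref{Sec:Lifting}, unless stated otherwise, $R$ is an Artinian local ring with residue field $k$, and $X$ is a Calabi-Yau threefold over $R$.
A bar denotes reduction to $k$.
\item A \emph{smooth curve} in $X$ is a connected closed subscheme that is smooth of relative dimension one over $R$.
\item $K_0$ denotes the Grothendieck group of perfect complexes.
\end{itemize}

\section{Rigid curves}\label{Sec:Rigid}

In this section, we reduce the construction of rigid curves to linear algebra on configurations of smooth curves.

\subsection{Unramified maps}

Let $f\colon\Gamma\to\bar X$ be an unramified map from a projective nodal curve.
\'Etale locally it is a regular embedding, so its cotangent complex is $N_f^\vee[1]$ for a vector bundle $N_f$ of rank two.
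By adjunction $\det N_f\simeq\omega_\Gamma$, and hence $\chi(N_f)=0$.
We call $f$ \defterm{rigid} if $H^0(N_f)=0$.

\begin{lemma}\label{Lem:RigidLifts}
Let $\cX$ be a Calabi-Yau threefold over a henselian local ring $O$, and let $R$ be an Artinian quotient of $O$.
Let $f\colon\Gamma\to\cX_R$ be a map from a flat family of connected projective nodal curves over $R$, such that $\bar f$ is rigid.
Then $f$ extends to a finite map to $\cX$ from a flat family of nodal curves over $O$.
\end{lemma}

\begin{proof}
The stack of stable maps to $\cX$ is algebraic and locally of finite type over $O$ \cite{AO}.
The obstructions to deforming $\bar f$ lie in $H^1(N_{\bar f})$, which vanishes since $\chi(N_{\bar f})=0$.
So the stack is smooth over $O$ at $\bar f$, and $f$ lifts because $O$ is strictly henselian.
The lifted map is finite since it is proper and its closed fiber is finite.
\end{proof}

\subsection{Configurations}

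\begin{definition}
A \defterm{configuration} is a finite family $(D_\alpha)$ of smooth curves in $X$.
\begin{enumerate}
\item An \defterm{incidence} is a triple $(\alpha,\beta,x)$, where $x\in D_\alpha(R)\cap D_\beta(R)$ and the tangent lines of $\bar D_\alpha$ and $\bar D_\beta$ at $\bar x$ are distinct.
It defines a linear map to a one-dimensional space,
\begin{equation}\label{Eq:Functional}
\bigoplus_\gamma H^0(N_{\bar D_\gamma})\longrightarrow
T_{\bar x}\bar X/(T_{\bar x}\bar D_\alpha+T_{\bar x}\bar D_\beta),
\qquad (\xi_\gamma)\mapsto \xi_\alpha(\bar x)-\xi_\beta(\bar x).
\end{equation}
\item A \defterm{motion} is a tuple $(\xi_\gamma)$ killed by the maps \eqref{Eq:Functional} of all incidences.
\end{enumerate}
\end{definition}

Different members of a configuration may have the same reduction.
Motions live on the closed fiber, but we only impose the incidences that hold over $R$.

\begin{lemma}\label{Lem:Concurrent}\
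\begin{enumerate}
\item Three affine lines in a vector space that meet pairwise and have linearly independent directions pass through one point.
\item Let $(\xi_\alpha)$ be a motion, and let $x\in X(R)$ be such that the tangent lines of the curves $D_\alpha$ containing $x$ span $T_{\bar x}\bar X$.
Then there is a vector $\dot x\in T_{\bar x}\bar X$ that maps to $\xi_\alpha(\bar x)$ for every $D_\alpha$ containing $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The three successive differences of the intersection points are multiples of the three directions, and their sum is zero.
Hence all of them vanish.

(2) Regard $\xi_\alpha(\bar x)$ as an affine line in $T_{\bar x}\bar X$ with direction $T_{\bar x}\bar D_\alpha$.
Two of these lines meet whenever their directions differ.
Choose three with independent directions, and let $\dot x$ be their common point.
The direction of any other line forms a basis together with two of the three, so that line contains $\dot x$ by (1).
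\end{proof}

\subsection{Gluing}

The next statement is where the Calabi-Yau form enters.

\begin{proposition}\label{Prop:Gluing}
Let $g\colon\widetilde\Gamma\to\bar X$ be an unramified map from a smooth projective curve, possibly disconnected.
Let $x_1,x'_1,\dots,x_r,x'_r\in\widetilde\Gamma$ be distinct points such that $g(x_i)=g(x'_i)$ and the two branches there have distinct tangent lines.
Let $E_i$ be the quotient of $T_{g(x_i)}\bar X$ by these two lines.
Assume that
\[e\colon H^0(N_g)\longrightarrow\bigoplus_{i=1}^rE_i,\qquad w\mapsto\big(w(x_i)-w(x'_i)\big)_i\]
is bijective.
Then the map $f\colon\Gamma\to\bar X$ obtained by identifying each $x_i$ with $x'_i$ is rigid.
\end{proposition}

\begin{proof}
Near the $i$-th node, choose formal coordinates $y_1,y_2,y_3$ on $\bar X$ in which the branches through $x_i$ and $x'_i$ are the $y_1$-axis and the $y_2$-axis.
Then $f$ is formally the embedding of $\{y_1y_2=y_3=0\}$.
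A section $v\in H^0(N_f)$ sends the equations $y_1y_2$ and $y_3$ to functions $a_i$ and $b_i$ on the node.
On the two branches it is given by the rational sections
\[\frac{a_i}{y_1}\,\partial_{y_2}+b_i\,\partial_{y_3}
\qquad\text{and}\qquad
\frac{a_i}{y_2}\,\partial_{y_1}+b_i\,\partial_{y_3}\]
of $N_g$.

Let $\Omega$ be a Calabi-Yau form, written locally as $h_i\,dy_1\wedge dy_2\wedge dy_3$.
For $w\in H^0(N_g)$, the expression $\Omega(-,v,w)$ is a rational $1$-form on $\widetilde\Gamma$, regular away from the marked points.
Its residues at $x_i$ and $x'_i$ are $h_i(0)a_i(0)\,dy_3(w(x_i))$ and $-h_i(0)a_i(0)\,dy_3(w(x'_i))$.
The residue theorem gives
\[\sum_i h_i(0)\,a_i(0)\,dy_3\big(w(x_i)-w(x'_i)\big)=0\qquad\text{for all }w.\]
Since $e$ is surjective, all $a_i(0)$ vanish.
So $v$ is a regular section of $N_g$.
Its $\partial_{y_3}$-components at $x_i$ and $x'_i$ both equal $b_i(0)$, which means $e(v)=0$.
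Since $e$ is injective, $v=0$.
\end{proof}

\subsection{\'Etale covers}

In our configurations, many incidences will occur at the same point of a curve.
We separate them by passing to covers that have no new deformations.

\begin{lemma}\label{Lem:Cover}
Let $D$ be a smooth connected projective curve of genus $g\geq2$ over $k$, and let $L$ be a line bundle of degree $g-1$.
For every sufficiently large prime $q$, there is an \'etale cover $\pi\colon\widetilde D\to D$ of degree $q$ such that $H^0(\widetilde D,\pi^*L)=H^0(D,L)$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of $D$, and let $\Theta\subseteq J$ be the divisor of those $\eta$ with $H^0(L\otimes\eta)\neq0$.
Fix a very ample line bundle $M$ on $J$.
The intersection $T$ of $g-1$ general members of $|M|$ through the origin meets $[q](\Theta)$ in a finite set.
Hence $\Theta\cap[q]^{-1}(T)$ is finite of length $q^{2g-2}(\Theta\cdot M^{g-1})$, and it contains $\Theta\cap J[q]$.

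For $q\neq\operatorname{char}k$, the group $J[q]$ has more than $q^{2g-1}$ subgroups of order $q$, and any two meet only in $0$.
So for large $q$ one of them, say $\langle\eta\rangle$, has no non-zero element in $\Theta$.
The cyclic cover with $\pi_*\O=\bigoplus_{j=0}^{q-1}\eta^j$ has the required property.
\end{proof}

\subsection{Fields of definition}

A derivation $\partial$ of $k$ defines a first-order deformation of $\bar X$, by base change along $a\mapsto a+\epsilon\,\partial a$.
This gives the \defterm{absolute Kodaira-Spencer map}
\[\kappa\colon\Der(k)\longrightarrow H^1(\bar X,T_{\bar X}).\]

\begin{lemma}\label{Lem:KS}
For the model over $k=k_X$ of a complex Calabi-Yau threefold $X$, the map $\kappa$ is injective.
\end{lemma}

\begin{proof}
Consider the stack over $\Qbar$ of Calabi-Yau threefolds with an ample section of the Picard scheme.
It is Deligne-Mumford since there are no vector fields.
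Its tangent spaces are the groups $H^1(T)$, since $H^1(\O)=H^2(\O)=0$.
The model of $X$ defines a $k$-point of an \'etale atlas $U$.
Let $F\subseteq k$ be the residue field of its image $u\in U$.
Then $X$ is defined over $F$, so $k$ is algebraic over $F$ by minimality.
The class $\kappa(\partial)$ is the tangent vector $\O_{U,u}\to F\xrightarrow{\partial}k$.
If it vanishes, then $\partial$ vanishes on $F$, and hence on $k$.
\end{proof}

\section{Configurations without motions}\label{Sec:Config}

In this section, we construct configurations of complete intersection curves that have no motions and pass through prescribed points.

\subsection{Results}

\begin{assumption}\label{Assumption}
One of the following holds:
\begin{enumerate}
\item[(A1)] $R=k$ has characteristic zero and the absolute Kodaira-Spencer map of $X$ is injective;
\item[(A2)] $R=W_n(\Fbar)$ for some $n\geq1$.
\end{enumerate}
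\end{assumption}

Condition (A1) is automatic for $R=\Qbar$.

We fix a line bundle $H$ on $X$ such that $\bar H$ is the square of a very ample line bundle, $H^i(\bar H^m)=0$ for all $i,m>0$, and
\[V:=H^0(\bar X,\bar H)\]
has dimension $N+1>100$.
Then $V_R:=H^0(X,H)$ is a free $R$-module with reduction $V$.
By Serre duality,
\begin{equation}\label{Eq:Vanishing}
H^1(\bar H^m)=H^2(\bar H^m)=0\qquad\text{for all }m\in\Z.
\end{equation}
A \defterm{complete intersection curve} is a smooth curve in $X$ cut out by two sections of $H$.

\begin{theorem}\label{Thm:Config}
Under Assumption \ref{Assumption}, let $\Sigma\subseteq X(R)$ be a finite set.
Then there is a configuration of complete intersection curves such that
\begin{enumerate}
\item it has no non-zero motion, and
\item for each $x\in\Sigma$, the tangent lines of its members containing $x$ span $T_{\bar x}\bar X$.
\end{enumerate}
\end{theorem}

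The proof occupies the rest of this section.
Embed $\bar X$ in $\P^N$ by $V$.
After enlarging $\Sigma$, we may assume that
\begin{equation}\label{Eq:Sigma}
\text{no non-zero section of $N_{\bar X/\P^N}$ vanishes at $\bar x$ for all $x\in\Sigma$.}
\end{equation}

\subsection{General position}

For a subspace $U\subseteq V$, let $Z(U)\subseteq\bar X$ be its base scheme.
We call $U$ \defterm{good} in the following three cases:
\begin{itemize}
\item $\dim U=1$ and the surface $Z(U)$ has finitely many singular points;
\item $\dim U=2$ and $Z(U)$ is a smooth curve;
\item $\dim U=3$ and $Z(U)$ is finite and reduced.
\end{itemize}
These are open conditions on $U$.

\begin{lemma}\label{Lem:Good}
Let $U\subseteq V$ be a good subspace.
\begin{enumerate}
\item If $\dim U\leq2$, then $U+kv$ is good of dimension $\dim U+1$ for general $v\in V$.
\item If $\dim U=2$, then every one-dimensional subspace of $U$ is good.
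Moreover, $D=Z(U)$ is connected and $H^0(N_D)=\Hom(U,V/U)$.
\item If $\dim U=3$, then every element of $V$ that vanishes on $Z(U)$ lies in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Bertini's theorem.
In (2), for $0\neq u\in U$ the surface $Z(ku)$ is smooth along its ample divisor $D$, so its singular locus is finite.
The Koszul resolution and \eqref{Eq:Vanishing} give $H^0(\O_D)=k$ and $H^0(\bar H|_D)=V/U$, and we have $N_D=U^\vee\otimes\bar H|_D$.
The Koszul resolution and \eqref{Eq:Vanishing} also give (3).
\end{proof}

We normalize the identification in (2) so that a section $\xi\in H^0(N_D)$ corresponds to the linear map $u\mapsto-du(\xi)$.

The configuration will depend on coordinates, so we cannot simply choose the coordinates afterwards to make all its curves smooth.
Instead, we choose coordinates for which every step of the construction has many smooth alternatives.
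We say that a statement holds for \defterm{almost all} $m\in\{0,\dots,N\}$ if it fails for at most $20$ values of $m$.
Since $N+1>100$, any five such statements hold simultaneously for some $m$.

\begin{lemma}\label{Lem:Basis}
A general basis $\bar s_0,\dots,\bar s_N$ of $V$ has the following properties, where $V_I$ denotes the span of the $\bar s_i$ with $i\in I$.
\begin{enumerate}
\item[(B1)] Let $|I|\leq6$, let $U\subseteq V_I$ be good of dimension at most two, and let $w\in V_I$.
For almost all $m$, we have $m\notin I$ and $U+k(\bar s_m+w)$ is good.
\item[(B2)] For distinct $i,j,m$, each of the pairs $(\bar s_i,\bar s_j)$, $(\bar s_i-\bar s_j,\bar s_m)$ and $(\bar s_i-\bar s_j,\bar s_j-\bar s_m)$ spans a good subspace.
\item[(B3)] For $x\in\Sigma$, we have $\bar s_0(\bar x)\neq0$, and any two of the sections $\bar s_i-(\bar s_i/\bar s_0)(\bar x)\,\bar s_0$ with $1\leq i\leq N$ span a good subspace.
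\end{enumerate}
\end{lemma}

\begin{proof}
(B1) Fix $I$ and a set $I'$ of $15$ indices outside $I$.
Consider the triples consisting of a basis, a good $U$ and a vector $w$, such that the conclusion fails for all $m\in I'$.
Given $(\bar s_i)_{i\in I}$, the pair $(U,w)$ depends on at most $8+6=14$ parameters.
Given also $(U,w)$, each $\bar s_m$ with $m\in I'$ lies in a proper closed subset of $V$, by Lemma \ref{Lem:Good}(1).
So these triples form a set of smaller dimension than the variety of bases.
For a general basis there are thus at most $14$ exceptional indices outside $I$, and at most $20$ in all.

(B2) Each of these pairs is a general pair of sections.

(B3) Each of these pairs is a general pair of sections vanishing at $\bar x$, and has independent differentials at $\bar x$.
Since $\bar H$ is the square of a very ample line bundle, the sections vanishing at $\bar x$ embed $\bar X\setminus\{\bar x\}$.
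Hence Bertini's theorem applies away from $\bar x$.
\end{proof}

\subsection{The configuration}

Fix a basis as in Lemma \ref{Lem:Basis}, and lift it to a basis $s_0,\dots,s_N$ of $V_R$.
For $x\in\Sigma$, put $a_i(x):=(s_i/s_0)(x)\in R$.
For $u,v\in V_R$, we call the submodule $\langle u,v\rangle$ a \defterm{good pencil} if $\bar u,\bar v$ span a good subspace of dimension two.
A good pencil $\ell$ cuts out a complete intersection curve $D_\ell\subseteq X$.

\begin{construction}\label{Const:Config}\
\begin{enumerate}
\item[(S1)] Choose a finitely generated subring $R_0\subseteq R$ containing all $a_i(x)$.
Under (A2), take $R_0=W_n(\F_{p^d})$ for a suitable $d$.
Choose a surjection $\Z[t_1,\dots,t_r]\to R_0$ such that each $a_i(x)$ is the image of a variable.
\item[(S2)] Choose a finite list of polynomials that starts with $0,1,t_1,\dots,t_r$, in which every later entry is a difference or a product of two earlier entries, and which contains generators of the kernel.
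Let $A\subseteq R_0$ be the set of their images.
\item[(S3)] Let $P\subseteq V_R$ consist of the sections
\[s_i-as_j\qquad(i\neq j,\ a\in A),\]
together with those sections
\[s_1-s_j-as_0\qquad(j\geq2,\ a\in A)\]
for which $\langle s_1-as_0,s_j\rangle$ is a good pencil.
\item[(S4)] Let $\cL$ be the set of all good pencils spanned by two elements of $P$.
Our configuration is $(D_\ell)_{\ell\in\cL}$.
\end{enumerate}
\end{construction}

The set $P$ contains every $s_i$.
For $u\in P$, the subspace $k\bar u$ is good by (B2) and Lemma \ref{Lem:Good}(2).
Each $\ell\in\cL$ lies in the span of at most six basis vectors.

From now on we fix a motion $(\xi_\ell)$ of this configuration, and regard $\xi_\ell$ as an element of $\Hom(\bar\ell,V/\bar\ell)$.
We first show that it is induced by first-order deformations of the surfaces defined by $P$.

\begin{lemma}\label{Lem:Velocity}
For each $u\in P$, there is an element $\dot u\in V/k\bar u$ such that
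\begin{equation}\label{Eq:Velocity}
\xi_\ell(\bar u)\equiv\dot u\pmod{\bar\ell}\qquad\text{for all $\ell\in\cL$ containing $u$.}
\end{equation}
\end{lemma}

\begin{proof}
For $\ell\ni u$, regard $\xi_\ell(\bar u)$ as an affine line $\Lambda_\ell\subseteq V/k\bar u$ with direction $\bar\ell/k\bar u$.
We have to show that these lines have a common point.

Suppose that $\ell$ and $\ell'$ contain $u$, and that $U=\bar\ell+\bar\ell'$ is good of dimension three.
Then $D_\ell\cap D_{\ell'}$ is cut out by three sections and is \'etale over $R$.
So every point of $Z(U)$ gives an incidence, at which the two tangent lines span the kernel of $d\bar u$.
Hence $\xi_\ell(\bar u)-\xi_{\ell'}(\bar u)$ vanishes on $Z(U)$.
By Lemma \ref{Lem:Good}(3) it is zero in $V/U$, which says that $\Lambda_\ell$ meets $\Lambda_{\ell'}$.

By (B1), we can choose distinct indices $m_1,m_2$ not occurring in $u$ such that the pencils $\ell_i=\langle u,s_{m_i}\rangle$ and the subspace $\bar\ell_1+\bar\ell_2$ are good.
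Let $\dot u$ be the intersection point of $\Lambda_{\ell_1}$ and $\Lambda_{\ell_2}$.

Now let $\ell\in\cL$ be any pencil containing $u$.
By (B1), we can choose a new index $m_3$, not occurring in $\ell$, such that $\ell_3=\langle u,s_{m_3}\rangle$ is good and its reduction spans a good subspace with each of $\bar\ell_1,\bar\ell_2,\bar\ell$.
Choose $m_4$ and $\ell_4$ in the same way, requiring in addition that $m_4\neq m_3$ and that $\bar\ell_3+\bar\ell_4$ is good.
Each choice involves at most five conditions.
Lemma \ref{Lem:Concurrent}(1), applied to the triples $(\ell_1,\ell_2,\ell_3)$ and $(\ell_1,\ell_2,\ell_4)$, shows that $\Lambda_{\ell_3}\cap\Lambda_{\ell_4}=\{\dot u\}$.
Applied to $(\ell_3,\ell_4,\ell)$, it shows that $\dot u\in\Lambda_\ell$.
\end{proof}

\subsection{Arithmetic}

For a derivation $\partial\colon R_0\to k$ and a section $u=\sum c_is_i$ with $c_i\in R_0$, we write $\partial u:=\sum(\partial c_i)\bar s_i$.

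\begin{lemma}\label{Lem:Arithmetic}
There exist $\phi\in\End(V)$ and a derivation $\partial\colon R_0\to k$ such that
\[\dot u\equiv\phi(\bar u)+\partial u\pmod{k\bar u}\qquad\text{for all }u\in P.\]
\end{lemma}

\begin{proof}
We only use \eqref{Eq:Velocity}, which is preserved when an endomorphism of $V$ is subtracted from all $\dot u$ and $\xi_\ell$.
It implies that
\begin{equation}\label{Eq:Collinear}
\dot w\equiv\dot u+\bar c\,\dot v\pmod{\bar u,\bar v}
\end{equation}
whenever $u$, $v$ and $w=u+cv$ lie in $P$ and $\langle u,v\rangle$ is a good pencil.

\emph{Normalization.}
After subtracting an endomorphism, we may assume that $\dot s_i=0$ for all $i$.
By (B2) and \eqref{Eq:Collinear}, for $u=s_i-as_j$ we can then write
\[\dot u=-\partial_{ij}(a)\,\bar s_j\]
with a unique $\partial_{ij}(a)\in k$.
We have $\partial_{ij}(0)=0$.
Subtracting a diagonal matrix with entries $\lambda_i$ adds $(\lambda_i-\lambda_j)\bar a$ to $\partial_{ij}(a)$.
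So we may also assume that $\partial_{i0}(1)=0$ for all $i\geq1$.

\emph{Multiplication.}
Let $i,j,m$ be distinct, and let $a,b,ab\in A$.
We have
\[s_i-ab\,s_m=(s_i-as_j)+a(s_j-bs_m).\]
Modulo the reductions of the two sections in parentheses, $\bar s_j\equiv\bar b\,\bar s_m$ and $\bar s_m\not\equiv0$.
If these two sections span a good pencil, then \eqref{Eq:Collinear} gives
\begin{equation}\label{Eq:Leibniz}
\partial_{im}(ab)=\bar b\,\partial_{ij}(a)+\bar a\,\partial_{jm}(b).
\end{equation}
For fixed $i,j,a,b$, the pencil is good for almost all $m$.
This follows from (B1) if $\bar b\neq0$, and from (B2) if $\bar b=0$.
For $a=b=1$, it is always good by (B2).

Taking $a=b=1$, first with $m=0$ and then with $j=0$, we find that $\partial_{ij}(1)=0$ for all $i\neq j$.
Taking $b=1$ gives $\partial_{ij}(a)=\partial_{im}(a)$ for almost all $m$, so $\partial_{ij}(a)$ does not depend on $j$.
Taking $a=1$ then shows that it does not depend on $i$.
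We obtain a single map $\partial\colon A\to k$ with $\partial0=\partial1=0$ and
\[\partial(ab)=\bar b\,\partial a+\bar a\,\partial b\qquad\text{whenever }a,b,ab\in A.\]

\emph{Subtraction.}
Let $w=s_1-s_j-cs_0$ be an element of $P$ of the second kind.
It lies in the good pencil $\langle s_1-s_j,s_0\rangle$, so $\dot w$ is a multiple of $\bar s_0$ by \eqref{Eq:Collinear}.
It also lies in the good pencil $\langle s_1-cs_0,s_j\rangle$, so this multiple is
\[\dot w=-(\partial c)\,\bar s_0.\]
Now let $a$, $b$ and $c=a-b$ lie in $A$.
By (B1), there is $j\geq2$ such that both $\langle s_1-cs_0,s_j\rangle$ and $\langle s_1-as_0,s_j-bs_0\rangle$ are good.
Then $w=(s_1-as_0)-(s_j-bs_0)$ lies in $P$, and \eqref{Eq:Collinear} gives
\[\partial(a-b)=\partial a-\partial b.\]

\emph{Conclusion.}
Consider the derivation $\Z[t_1,\dots,t_r]\to k$ that sends each variable to the value of $\partial$ on its image in $A$.
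By induction along the list in (S2), it sends every entry of the list to the value of $\partial$ on the image of that entry.
In particular it kills the generators of the kernel.
Hence it descends to a derivation $R_0\to k$ extending $\partial$.
The formulas above say that $\dot u=\partial u$ for all $u\in P$, after our normalization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Config}]
Let $x\in\Sigma$, and put $u_i:=s_i-a_i(x)s_0\in P$ for $1\leq i\leq N$.
By (B3), all pencils $\langle u_i,u_j\rangle$ with $i\neq j$ belong to $\cL$, and their curves contain $x$.
Since $\bar H$ is very ample, three of the differentials $d\bar u_i$ form a basis of the cotangent space at $\bar x$.
The three corresponding curves have independent tangent lines.
This proves (2).

Let $\dot x\in T_{\bar x}\bar X$ be given by Lemma \ref{Lem:Concurrent}(2), and let $\phi$ and $\partial$ be given by Lemma \ref{Lem:Arithmetic}.
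For every $i$ we have
\[d\bar u_i(\dot x)=-\dot u_i(\bar x)=-\phi(\bar u_i)(\bar x)+\partial a_i(x)\cdot\bar s_0(\bar x).\]
Let $\theta$ be the vector field on $\P^N$ induced by $\phi$.
Let $\partial x\in T_{\bar x}\P^N$ be the vector with components $\partial a_i(x)$ in the affine coordinates $\bar s_i/\bar s_0$.
The displayed equations say that $\dot x=\partial x-\theta(\bar x)$, so
\begin{equation}\label{Eq:Tangent}
\partial x-\theta(\bar x)\in T_{\bar x}\bar X\qquad\text{for all }x\in\Sigma.
\end{equation}

We claim that $\partial=0$.
Under (A2), this holds because $R_0$ is generated by a root of unity of order prime to $p$.
Under (A1), extend $\partial$ to a derivation of $k$.
Applying $-\partial$ to the coefficients of the equations of $X$ defines a section $\nu\in H^0(N_{X/\P^N})$, whose image in $H^1(T_X)$ is $\kappa(\partial)$ up to sign.
If $F$ is an equation of $X$, then applying $\partial$ to $F(x)=0$ gives $(\partial F)(x)+dF(\partial x)=0$.
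Hence $\nu(x)$ is the normal component of $\partial x$.
By \eqref{Eq:Tangent} and \eqref{Eq:Sigma}, the section $\nu$ is the normal component of $\theta|_X$.
Therefore $\kappa(\partial)=0$, and $\partial=0$ by (A1).

In both cases, \eqref{Eq:Tangent} and \eqref{Eq:Sigma} now show that $\theta$ is tangent to $\bar X$.
Since $H^0(T_{\bar X})=0$, it vanishes along $\bar X$.
The zero set of $\theta$ is the union of the projectivized eigenspaces of $\phi^\vee$, and $\bar X$ is irreducible and spans $\P^N$.
So $\phi$ is a scalar.
Then all $\dot u$ vanish, and all $\xi_\ell$ vanish by \eqref{Eq:Velocity}.
This proves (1).
\end{proof}

\section{Rigidification and lifting}\label{Sec:Lifting}

In this section, we prove Theorem \ref{Thm:A}, Theorem \ref{Thm:B} and Corollary \ref{Cor:C}.

\subsection{Results}

We state two theorems and derive their consequences.
The theorems are proved in \S\ref{ss:Rigidification} and \S\ref{ss:Lifting}.

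\begin{theorem}\label{Thm:Rigidification}
Under Assumption \ref{Assumption}, let $C\subseteq X$ be a smooth curve.
Then there is a map $f\colon\Gamma\to X$ from a connected nodal curve over $R$ such that
\begin{enumerate}
\item $\Gamma$ is obtained from the disjoint union of $C$ and finitely many \'etale covers of complete intersection curves, by identifying disjoint sections in pairs, and
\item $\bar f$ is rigid.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Thm:Lifting}
Let $\cX$ be a Calabi-Yau threefold over a henselian local ring $O$, and let $R'$ be an Artinian quotient of $O$.
Assume that $\cX_{R'}\simeq X\otimes_RR'$ for a local homomorphism $R\to R'$, where $(R,X)$ satisfies Assumption \ref{Assumption}.
Then every class in the image of $K_0(X)\to K_0(\cX_{R'})$ lifts to $K_0(\cX)$.
\end{theorem}

\begin{corollary}\label{Cor:Belyi}
A smooth connected curve in a complex Calabi-Yau threefold $X$ is a component of a rigid curve if and only if it is defined over $k_X$.
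The other components can then be taken to be \'etale covers of complete intersection curves.
\end{corollary}

\begin{proof}
A connected rigid curve is an isolated point of the stack of stable maps to $X$.
This stack is defined over $k_X$, so the curve and its components are defined over $k_X$.
The converse follows from Theorem \ref{Thm:Rigidification} and Lemma \ref{Lem:KS}.
\end{proof}

\begin{corollary}\label{Cor:Chow}
Let $\cX$ be a Calabi-Yau threefold over a henselian discrete valuation ring $O$ with fraction field $K$ and residue field $k=\Qbar$ or $\Fbar$.
Then $\CH^*(\cX_K)\to\CH^*(\cX_k)$ is surjective.
If $O=W(\Fbar)$, then $K_0(\cX)\to K_0(\cX\otimes O/p^n)$ is surjective for all $n\geq1$.
\end{corollary}

\begin{proof}
The second statement is Theorem \ref{Thm:Lifting} with $R=R'=O/p^n$.
For the first, points lift because $\cX$ is smooth, and divisor classes lift because $H^2(\O_{\cX_k})=0$.
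The class of an integral curve $Z$ is $-c_2(\O_Z)$ \cite[Ex.~15.3.1]{Ful}.
It lifts by Theorem \ref{Thm:Lifting} with $R=R'=k$, since Chern classes commute with specialization.
\end{proof}

\begin{corollary}\label{Cor:Perf}
Let $\cX\to B$ be a smooth projective family of complex Calabi-Yau threefolds over a scheme of finite type, and let $b\in B(\C)$.
Every connected component of $\uPerf(\cX_b)$ contains a complex that extends over an \'etale neighborhood of $b$.
\end{corollary}

\begin{proof}
Put $X=\cX_b$.
The connected components of $\uPerf(X)$ form a commutative monoid under direct sum.
Scaling the connecting map of an exact triangle joins its middle term to the sum of its outer terms.
Hence this monoid is a group, and the component of a complex depends only on its class in $K_0(X)$.

Any perfect complex on $X$ is defined over a finitely generated $k_X$-subalgebra of $\C$.
Specializing to a $k_X$-point gives a complex over $k_X$ in the same component.
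We apply Theorem \ref{Thm:Lifting} with $R=k_X$, $R'=\C$, and $O$ the henselization of $B$ at $b$.
It gives a perfect complex on $\cX_O$ whose restriction to $X$ has the same class in $K_0(X)$.
This complex is defined over an \'etale neighborhood of $b$.
\end{proof}

\subsection{Rigidification}\label{ss:Rigidification}

\begin{proof}[Proof of Theorem \ref{Thm:Rigidification}]
Let $h=\dim H^0(N_{\bar C})$.
The degrees of the line subbundles of $N_{\bar C}$ are bounded above, so there is an integer $z\geq0$ such that every non-zero section has at most $z$ zeros.
Let $\Sigma\subseteq C(R)$ consist of $z+h$ points with distinct reductions, and let $(D_\alpha)$ be the configuration given by Theorem \ref{Thm:Config}.

Since this configuration has no non-zero motion, we can select finitely many of its incidences whose maps \eqref{Eq:Functional} form a basis of the dual of $\bigoplus_\alpha H^0(N_{\bar D_\alpha})$.

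Next we select $h$ incidences between $C$ and the $D_\alpha$, at distinct points of $\Sigma$, whose maps are linearly independent on $H^0(N_{\bar C})$.
Suppose that fewer than $h$ have been selected, and let $\xi\in H^0(N_{\bar C})$ be a non-zero section killed by all of them.
Then $\xi(\bar x)\neq0$ for some unused point $x\in\Sigma$.
The tangent lines of the curves $D_\alpha$ containing $x$ span the two-dimensional normal space of $\bar C$ at $\bar x$.
So one of them maps to a line that does not contain $\xi(\bar x)$, and we select the corresponding incidence.

The selected incidences together define a block triangular map
\begin{equation}\label{Eq:Bijective}
H^0(N_{\bar C})\oplus\bigoplus_\alpha H^0(N_{\bar D_\alpha})\longrightarrow\bigoplus_iE_i
\end{equation}
with invertible diagonal blocks.
It is therefore bijective.

Each $\bar D_\alpha$ has normal bundle $\bar H^{\oplus2}$ and canonical bundle $\bar H^{2}$.
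So it has genus $g\geq2$, and $\bar H$ has degree $g-1$ on it.
By Lemma \ref{Lem:Cover}, it has an \'etale cover whose degree exceeds the number of selected incidences, and on which the normal bundle acquires no new sections.
This cover lifts uniquely to an \'etale cover $\widetilde D_\alpha\to D_\alpha$.

Lift the points of the selected incidences to pairwise disjoint sections of $C\sqcup\bigsqcup_\alpha\widetilde D_\alpha$, and identify the two sections that belong to each incidence.
We obtain a nodal curve over $R$ with a map to $X$.
Its closed fiber is rigid by Proposition \ref{Prop:Gluing}, since the map $e$ there is \eqref{Eq:Bijective}.
Let $\Gamma$ be the connected component containing $C$.
\end{proof}

\subsection{Lifting}\label{ss:Lifting}

\begin{proof}[Proof of Theorem \ref{Thm:Lifting}]
Let $S\subseteq K_0(X)$ be the subring of classes whose images in $K_0(\cX_{R'})$ lift to $K_0(\cX)$.
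We show in three steps that $S=K_0(X)$.
We use that a coherent sheaf on $\cX$ which is flat over $O$ is a perfect complex.

First, $S$ contains the following classes.
\begin{itemize}
\item Line bundles, since the Picard scheme of $\cX$ is \'etale over $O$.
\item Structure sheaves of $R$-points, since $\cX$ is smooth.
\item Direct images of structure sheaves of \'etale covers of complete intersection curves.
Indeed, $H$ lifts, and its sections lift because $H^1(\bar H)=0$.
Finite \'etale covers of proper schemes lift over henselian local rings.
\end{itemize}

Second, let $C\subseteq X$ be a smooth curve, and let $f\colon\Gamma\to X$ be as in Theorem \ref{Thm:Rigidification}.
By Lemma \ref{Lem:RigidLifts}, applied to $f\otimes_RR'$, we have $[f_*\O_\Gamma]\in S$.
The gluing description of $\Gamma$ gives
\[[f_*\O_\Gamma]=[\O_C]+\sum_\alpha[f_*\O_{\widetilde D_\alpha}]-\sum_i[\O_{x_i}],\]
where the $x_i\in X(R)$ are the images of the nodes.
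Hence $[\O_C]\in S$.

Third, let $E$ be a vector bundle of rank $r\geq2$ on $X$.
We argue as in Kleiman's smoothing theorem \cite{Kle}.
After twisting by a line bundle, we may assume that $H^1(\b E)=0$ and that the global sections of $\bar E$ generate its $1$-jets.
A general map $\O^{r-1}\to\bar E$ is then transverse to the rank strata.
The locus where its rank drops by two has codimension six and is empty, so its degeneracy locus is a disjoint union of smooth curves.
Lift this map to $X$, and let $C$ be the degeneracy scheme of the lift.
The Hilbert-Burch complex is a resolution on the closed fiber.
By the local criterion of flatness, $C$ is therefore flat over $R$, hence smooth, and
\[0\to\O_X^{r-1}\to E\to\det E\to\det E|_C\to0\]
is exact.
The first two steps give $[E]\in S$.
Since vector bundles generate $K_0(X)$, this completes the proof.
\end{proof}

\section{Griffiths groups}\label{Sec:Griff}

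In this section, we deduce Theorem \ref{Thm:D} from the lifting theorem over truncated Witt rings.

\subsection{Results}

\begin{theorem}\label{Thm:Griff}
The Griffiths group of every complex Calabi-Yau threefold has infinite rank.
\end{theorem}

We reduce this to a $p$-adic statement.
Let $p\geq5$, let $W=W(\Fbar)$ and $K=W[1/p]$, and let $\cX$ be a Calabi-Yau threefold over $W$.
For a $W$-scheme $\cY$, write $\cY_n=\cY\otimes W/p^n$.
Put
\[G:=\ker\big(K_0(\cX)\to K_0(\cX_1)\big).\]

\begin{proposition}\label{Prop:Invariant}
There exist a finite-dimensional $\Q_p$-subspace $F\subseteq K$ and a homomorphism
\[\overline\Phi\colon G\longrightarrow K/F\]
with the following properties.
\begin{enumerate}
\item Its image has infinite rank.
\item It kills every class whose Chern character is algebraically trivial in $\CH^*(\cX_{\overline K})_\Q$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm:Griff}]
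Spread the given threefold out to a family of Calabi-Yau threefolds over a finitely generated subring $B\subseteq\C$ that is smooth over $\Z[1/6]$.
Choose an $\Fbar$-point of $\Spec B$, and \'etale coordinates near it.
Lifting the values of these coordinates to algebraically independent elements of $W$ gives an injection $B\to W$.
Let $\cX$ be the resulting threefold over $W$.

By Proposition \ref{Prop:Invariant}, the quotient of $\CH^*(\cX_{\overline K})_\Q$ by algebraic equivalence is infinite-dimensional.
Cycles modulo algebraic equivalence do not change under extensions of algebraically closed fields, so the same holds for the given complex threefold.
Its rational cohomology is finite-dimensional, and homological and algebraic equivalence agree rationally for divisors and $0$-cycles.
Hence its Griffiths group has infinite rank.
\end{proof}

\subsection{Relative $K$-theory}

Write $K_i(Y,Z)$ for the homotopy groups of the fiber of $K(Y)\to K(Z)$, and $W\langle y\rangle$ for the $p$-adic completion of $W[y]$.
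An \emph{isogeny} of pro-abelian groups is an isomorphism modulo the pro-groups killed by a power of $p$.
We use the following known results.

\begin{enumerate}
\item[(K1)] Let $\cY$ be $\cX$ or $\cX\otimes_WW\langle y\rangle$.
There is an isogeny
\[\big\{K_0(\cY_n,\cY_1)\big\}_n\ \sim\ \Big\{\bigoplus_{i\geq0}H^{2i+1}\big(\cY_n,\Omega^{\leq i}_{\cY_n/W_n}\big)\Big\}_n,\]
natural with respect to $W$-morphisms between these schemes.

Indeed, Beilinson \cite{Bei} constructs a natural quasi-isogeny between $\{K(B/p^n,(p))\}_n$ and the suspended cyclic complexes $\{CC(B/p^n)[1]\}_n$.
It applies to every $p$-adically complete ring $B$ with bounded $p$-torsion such that $B/p$ has finite stable range.
The displayed isogeny follows by descent along a finite affine cover and the Hochschild-Kostant-Rosenberg decomposition of the cyclic complex.
That decomposition is available because $p$ exceeds the relative dimension of $\cY_n$.

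\item[(K2)] The cyclotomic trace identifies the relative $K$-theory of $(\cX_n,\cX_1)$ with its relative topological cyclic homology $TC(-;\Z_p)$.
This is McCarthy's theorem \cite{McC}, together with the fact that these relative $K$-groups are $p$-groups of bounded exponent \cite{GH2}.

\item[(K3)] The $\Q_p$-vector space $\pi_1TC(\cX_1;\Z_p)\otimes\Q$ is finite-dimensional.
Indeed, there is a spectral sequence from the continuous \'etale cohomology groups $H^s(\cX_1,W\Omega^t_{\log})$ to $\pi_{t-s}TC(\cX_1;\Z_p)$ \cite{GH1}.
Rationally, these groups are the subspaces of crystalline cohomology on which Frobenius acts as $p^t$, and these are finite-dimensional over $\Q_p$ \cite{Mil}.
\end{enumerate}

\begin{construction}\label{Const:Phi}
Since $H^2(\O_{\cX_1})=0$, we can fix an isomorphism $H^3(\O_\cX)\simeq W$.
We have $H^3(\Omega^1_{\cX_1})=H^0(T_{\cX_1})^\vee=0$, so the projections
\[H^3(\cX_n,\Omega^{\leq1})\longrightarrow H^3(\O_{\cX_n})\simeq W/p^n\]
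are surjective.
Compose them with the component $i=1$ of (K1), and multiply by a sufficiently large power of $p$.
We obtain a morphism of pro-groups
\begin{equation}\label{Eq:Pro}
\{K_0(\cX_n,\cX_1)\}_n\longrightarrow\{W/p^n\}_n
\end{equation}
whose cokernel is killed by $p^c$ for some $c$.
Passing to the limit gives a homomorphism
\[\Phi\colon K_0(\cX,\cX_1)\longrightarrow W.\]
Let $F\subseteq K$ be the $\Q_p$-span of the image of $K_1(\cX_1)\to K_0(\cX,\cX_1)\xrightarrow{\Phi}W$.
Since $G$ is the cokernel of the first map, $\Phi$ induces $\overline\Phi\colon G\to K/F$.
\end{construction}

\begin{lemma}\label{Lem:Finite}
The $\Q_p$-vector space $F$ is finite-dimensional.
\end{lemma}

\begin{proof}
By (K2), the boundary maps $K_1(\cX_1)\to K_0(\cX_n,\cX_1)$ factor through $\pi_1TC(\cX_1;\Z_p)$, compatibly in $n$.
The resulting homomorphism $\pi_1TC(\cX_1;\Z_p)\to W$ is $\Z_p$-linear, because $W$ is $p$-adically separated.
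Now apply (K3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Invariant}(1)]
Compare the exact sequences
\begin{align*}
&K_1(\cX_1)\to K_0(\cX,\cX_1)\to K_0(\cX)\to K_0(\cX_1),\\
&K_1(\cX_1)\to K_0(\cX_n,\cX_1)\to K_0(\cX_n)\to K_0(\cX_1).
\end{align*}
By Corollary \ref{Cor:Chow}, the map $K_0(\cX)\to K_0(\cX_n)$ is surjective.
Hence so is $K_0(\cX,\cX_1)\to K_0(\cX_n,\cX_1)$, for every $n$.
Since the cokernel of \eqref{Eq:Pro} is killed by $p^c$, the closure of the image of $\Phi$ contains $p^cW$.
Finite-dimensional $\Q_p$-subspaces of $K$ are closed, and $K$ is infinite-dimensional over $\Q_p$.
So the image of $\Phi$ spans an infinite-dimensional $\Q_p$-subspace.
By Lemma \ref{Lem:Finite}, the image of $\overline\Phi$ has infinite rank.
\end{proof}

\subsection{Algebraic equivalence}

We first show that $\Phi$ is constant on $p$-adic discs.

\begin{lemma}\label{Lem:Disc}
Let $\cY=\cX\otimes_WW\langle y\rangle$ and $\zeta\in K_0(\cY,\cY_1)$.
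Then $\Phi(\zeta|_{y=0})=\Phi(\zeta|_{y=1})$.
\end{lemma}

\begin{proof}
By (K1), a multiple of $\zeta$ by a power of $p$ defines a compatible system of classes in $H^3(\cY_n,\Omega^{\leq1})$.
Their images in $H^3(\O_{\cY_n})\simeq(W/p^n)[y]$ define a series $g\in W\langle y\rangle$.
By naturality, $g(0)$ and $g(1)$ are equal to $\Phi(\zeta|_{y=0})$ and $\Phi(\zeta|_{y=1})$, up to a common power of $p$.

A class that comes from $H^3(\cY_n,\Omega^{\leq1})$ is killed by the de Rham differential
\[H^3(\O_{\cY_n})\longrightarrow H^3(\Omega^1_{\cY_n}).\]
The component of this map in the direct summand $H^3(\O_{\cY_n})\,dy$ is differentiation with respect to $y$.
Hence $g'=0$, and $g$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Invariant}(2)]
We first note that $K_0(\cX)\to K_0(\cX_K)$ is bijective.
It is surjective since $\cX$ is regular, and its kernel is the image of the pushforward $i_*$ from the closed fiber.
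This image is zero, because $i_*i^*=0$ and $i^*$ is surjective by Corollary \ref{Cor:Chow}.

Let $z\in G$ have algebraically trivial Chern character.
Since $K/F$ is torsion-free, we may replace $z$ by a non-zero multiple at any stage.
The Chern character is a rational isomorphism.
So we may assume that, over a finite extension $L$ of $K$, the class $z$ is the difference of two fibers of a class in $K_0(T\times\cX_L)$, where $T$ is a smooth projective geometrically connected curve.

Transforming this class by the Poincar\'e bundle gives a family parametrized by the Jacobian of $T$.
Let $J$ be the Weil restriction of this Jacobian to $K$.
Pushing forward along $L/K$ gives a class $\cZ\in K_0(J\times\cX_K)$ such that
\[J(K)\longrightarrow K_0(\cX_K),\qquad x\mapsto\cZ_x-\cZ_0\]
is a homomorphism whose image contains $[L:K]\,z$.
So we may assume that $z=\cZ_x-\cZ_0$ for some $x\in J(K)$.

Let $\cJ$ be the N\'eron model of $J$ over $W$.
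The group $\cJ(\Fbar)$ is torsion, so we may also assume that $x\in\cJ(W)$ reduces to $0$.
Since $\cJ\times_W\cX$ is regular, $\cZ$ extends to it.
The equality $z=\cZ_x-\cZ_0$ then holds in $K_0(\cX)$, by the first paragraph.

Choose \'etale coordinates $t$ on $\cJ$ that vanish on the zero section.
The equations $t=y\cdot t(x)$ define a map
\[\gamma\colon\Spec W\langle y\rangle\longrightarrow\cJ\]
that is constant modulo $p$ and satisfies $\gamma(0)=0$ and $\gamma(1)=x$.
On $\cY=\cX\otimes_WW\langle y\rangle$, the class $\gamma^*\cZ-\cZ_0$ restricts to zero on $\cY_1$.
Hence it lifts to a class $\zeta\in K_0(\cY,\cY_1)$.
The difference $\zeta|_{y=1}-\zeta|_{y=0}\in K_0(\cX,\cX_1)$ is a lift of $z$, and $\Phi$ kills it by Lemma \ref{Lem:Disc}.
Therefore $\overline\Phi(z)=0$.
\end{proof}

\end{document}
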